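\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\oF}{\overline{\mathbf{F}}_p}
\newcommand{\ok}{\overline{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\ptau}{{}^{\mathrm{p}}\tau}
\newcommand{\RGamma}{\mathrm{R}\Gamma}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
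\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pr}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{question}[equation]{Question}

\title[Formality and projective reduction]{The standard conjectures imply formality for rigid-analytic spaces with projective reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth rigid-analytic space over a finite extension of $\bQ_p$ that has a formal model with projective special fiber. Assuming Grothendieck's standard conjectures over $\oF$, we prove that $X$ satisfies the weight-monodromy conjecture and the hard Lefschetz theorem, and that its \'etale and de Rham cohomology algebras are formal. The model may be arbitrarily singular, and no form of semistable reduction is assumed. The main unconditional step shows that the weight spectral sequence of $X$ can be recovered from the special fiber and a single affine chart of the model.
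\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a $p$-adic substitute for the K\"ahler condition. Fix a finite extension $K$ of $\bQ_p$. A smooth rigid-analytic space over $K$ has \emph{projective reduction} if it is the generic fiber of an admissible formal $\cO_K$-scheme with projective special fiber. Such a space is proper, but it need not be algebraic.

Compact K\"ahler manifolds have formal cohomology algebras \cite{DGMS}. Petrov and Zavyalov showed that formality can fail for smooth proper rigid-analytic spaces, and they found a sufficient condition for it:

\begin{thm}[{\cite[Theorem 1.2]{PZ}}]\label{thm:PZ}
Let $X$ be smooth and proper over $K$, and let $\ell$ be any prime. If all the groups $\hH^i_{\et}(X_{\bC_p},\bQ_\ell)$ satisfy the weight-monodromy conjecture, then $\RGamma_{\et}(X_{\bC_p},\bQ_\ell)$ is a formal $E_\infty$-algebra. If moreover $\ell=p$, then so is $\RGamma_{\mathrm{dR}}(X/K)$.
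\end{thm}

The hypothesis means that, on the Weil--Deligne representation attached to $\hH^i_{\et}$, the monodromy operator induces isomorphisms $N^m\colon\gr^W_{i+m}\to\gr^W_{i-m}$ for all $m\geq0$. Here $W$ is the filtration by Frobenius weights.

Petrov and Zavyalov ask whether projective reduction implies formality \cite[Question 1.5]{PZ}. As they observe, this would follow from a conjecture of Hansen and Zavyalov \cite[Conjecture 1.4.7]{HZ}, which predicts weight-monodromy for all spaces with projective reduction. Our main result derives both statements from the standard conjectures on algebraic cycles.

\begin{thm}[Theorem~\ref{thm:main} and Corollary~\ref{cor:formality}]\label{thm:intro}
Let $\ell\neq p$, and assume the standard conjectures for $\ell$-adic cohomology over $\oF$. Let $\cX$ be an admissible formal $\cO_K$-scheme with projective special fiber $Y$ and smooth generic fiber $X$ of pure dimension $d$.
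\begin{enumerate}
\item Every $\hH^i_{\et}(X_{\bC_p},\bQ_\ell)$ satisfies the weight-monodromy conjecture.
\item If $L$ is the first Chern class of an ample line bundle on $Y$, then for all $j\geq 0$ the map $L^j\colon\hH^{d-j}_{\et}(X_{\bC_p},\bQ_\ell)\to\hH^{d+j}_{\et}(X_{\bC_p},\bQ_\ell(j))$ is an isomorphism.
\item The $E_\infty$-algebra $\RGamma_{\et}(X_{\bC_p},\bQ_\ell)$ is formal.
\end{enumerate}
Suppose in addition that numerically trivial cycles over $\oF$ vanish in rational crystalline cohomology. Then (1) and (3) also hold with $\bQ_p$-coefficients, and $\RGamma_{\mathrm{dR}}(X/K)$ is formal.
\end{thm}

The conjectures we assume are stated in Definition~\ref{defn:standard}. We do not obtain an unconditional answer to the question of \cite{PZ}. The theorem does show that a negative answer, or a counterexample to the conjecture of Hansen and Zavyalov, would refute the standard conjectures. Note that (1) contains Deligne's weight-monodromy conjecture for projective varieties, which is open.

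The closest earlier result is due to M.~Saito \cite[Theorem 0.4]{MS}, who built on work of Rapoport and Zink \cite{RZ}. He deduced weight-monodromy from the standard conjectures for projective strictly semistable schemes. By de Jong's theorem \cite{dJ}, this covers all smooth projective varieties. The reduction to the semistable case is not available for rigid-analytic spaces. De Jong's method begins by fibering a variety in curves, whereas a space with projective reduction may have no non-constant meromorphic functions. Semistable alterations exist locally on $\cX$, and they are used in this way in \cite{HZ}, but it is not known how to glue them.

We replace global alterations by the following unconditional statement. If $\cF$ is a mixed perverse sheaf on $\bP^n$, let $E(\cF)$ be the first page of its weight spectral sequence. Given a hyperplane, let $E^\circ(\cF)$ be the part of $E(\cF)$ contributed by the simple constituents of $\cF$ that are not supported in the hyperplane. We write $\Psi$ for perverse nearby cycles.

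\begin{thm}[Theorem~\ref{thm:algebraization}]\label{thm:intro-alg}
Let $\cX$ be as in Theorem~\ref{thm:intro}, and embed $Y$ in $\bP^n$. There are a hyperplane, finitely many projective strictly semistable schemes $\cZ_\alpha$, and morphisms $f_\alpha$ from their special fibers to $\bP^n$, such that
\[
E(\Psi_{\cX})\quad\text{is a direct summand of}\quad\bigoplus_\alpha E^\circ\bigl(\pH^0(\rR f_{\alpha*}\Psi_{\cZ_\alpha})\bigr),
\]
compatibly with the differential, the monodromy operator, and the hyperplane class.
\end{thm}

The passage from $E$ to $E^\circ$ need not preserve the cohomology of the differential. So we cannot simply apply Saito's theorem to the $\cZ_\alpha$, and our method leaves the following open.

\begin{question}
Does the weight-monodromy conjecture for smooth projective varieties imply it for rigid-analytic spaces with projective reduction?
\end{question}

\subsection*{Idea of the proof}
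The sheaf $\Psi_{\cX}$ has finitely many simple constituents. Since $Y$ is projective, a single affine open subset $U\subset Y$ meets all of their supports. The constituents, and the extensions between them, are then recovered from $\Psi_{\cX}|_U$ by intermediate extension. The formal affine chart over $U$ is algebraizable by Elkik's theorem, so we can compactify it algebraically and apply de Jong's theorem. This compactification is unrelated to $\cX$ outside $U$, and the functor $E^\circ$ discards what it adds. This proves Theorem~\ref{thm:intro-alg}.

Next we need a property that passes to $\ell$-adic direct summands and implies weight-monodromy. We use semisimplicity under the algebra generated by the differential and the two copies of $\fsl$ attached to $L$ and $N$. Lemma~\ref{lm:hodge} shows that this property suffices. That lemma is a variant of the Laplacian argument of Deligne and M.~Saito presented in \cite[\S4]{GNA}.

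To prove semisimplicity of $E^\circ$, we realize it inside the Rapoport--Zink spectral sequence of $\cZ_\alpha$ as the image of a self-adjoint algebraic projector. We then use positivity of the trace form on correspondences, as in \cite{MS}. The hyperplane class is only semiample on the special fiber of $\cZ_\alpha$, so the polarization we need is a limit of polarizations defined by ample classes. Limits of this kind come from de Cataldo and Migliorini \cite{dCM}. The algebraicity of our projectors is close to results of \cite{CH} and \cite{dCM2}.

\section{Recollections on the standard conjectures}

Let $k$ be the residue field of $K$, and fix a prime $\ell\neq p$. For a variety $S$ over $k$ or $\ok$, we write $\hH^*(S)$ for its geometric cohomology with $\bQ_\ell$-coefficients. We fix a generator of $\bQ_\ell(1)$ and display Tate twists only when weights matter. An \emph{algebraic class} is the class of a cycle with rational coefficients.

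\begin{defn}\label{defn:standard}
By the \emph{standard conjectures} we mean the following assertions for all connected smooth projective varieties $S$ over $\ok$.
\begin{enumerate}
\item[(D)] A numerically trivial cycle has zero class in $\hH^*(S)$.
\item[(I)] Let $\eta$ be an ample class, let $r=\dim S-2j\geq0$, and let $z\in\hH^{2j}(S)$ be a non-zero algebraic class with $\eta^{r+1}z=0$. Then $(-1)^j\int_S\eta^rz^2>0$.
\end{enumerate}
\end{defn}

We assume (D) for the rest of this section. Let $V$ be a finite direct sum of spaces $\hH^*(S)$ with $S$ smooth and projective. A linear map between two such spaces is \emph{algebraic} if it is induced by algebraic classes, of any codimensions, on products. A subspace is \emph{algebraic} if it is the image of an algebraic map.

The K\"unneth projectors are algebraic \cite{KM}. By (D) and \cite{Ja}, homological motives form a semisimple abelian category, on which $\hH^*$ is exact and faithful. We will use two consequences.
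\begin{itemize}
\item The orthogonal of an algebraic subspace under Poincar\'e duality is algebraic. If $V$ is the direct sum of two algebraic subspaces, then the two projectors are algebraic.
\item The algebraic endomorphisms of $V$ form a finite-dimensional semisimple $\bQ$-algebra $R(V)$. The form $(a,b)\mapsto\Tr(ab\,|\,V)$ on it is $\bQ$-valued and non-degenerate.
\end{itemize}

A \emph{Lefschetz pair} on a finite-dimensional vector space is a pair of operators $(e,h)$ with the following properties. The operator $h$ is diagonalizable with integer eigenvalues, $[h,e]=2e$, and $e^i$ maps the $(-i)$-eigenspace of $h$ isomorphically onto the $i$-eigenspace for all $i\geq0$. Such a pair extends uniquely to an $\fsl$-triple $(e,h,e^-)$, and any operator commuting with $e$ and $h$ commutes with $e^-$. We put $w(e,h)=\exp(e)\exp(-e^-)\exp(e)$. If $e^-v=0$ and $hv=-rv$, then
\begin{equation}\label{eqn:weyl}
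w(e,h)(e^iv)=(-1)^i\frac{i!}{(r-i)!}\,e^{r-i}v\qquad(0\leq i\leq r).
\end{equation}

\begin{lm}\label{lm:lowering}
Let $(e,h)$ be a Lefschetz pair in $R=R(V)$. Then $e^-$ and $w(e,h)$ lie in $R$. For fixed $h$, they depend continuously on $e$ in the real topology of $R$.
\end{lm}
\begin{proof}
Let $R_i$ be the $i$-eigenspace of $\ad h$. The map $(\ad e)^2\colon R_{-2}\to R_2$ is injective, because this holds with $\End(V)$ in place of $R$. The two spaces are dual under the trace form, so the map is bijective. Now $e^-$ is the unique operator of weight $-2$ that satisfies the linear equation $(\ad e)^2e^-=-2e$. Both claims follow.
\end{proof}

Let $S$ be connected, smooth and projective, with a rational ample class $\eta$. Let $h$ act on $\hH^q(S)$ by $q-\dim S$. Then $(\eta,h)$ is a Lefschetz pair by \cite[Th\'eor\`eme 4.1.1]{De}. Put $\epsilon(q)=(-1)^{q(q+1)/2}$, and define
\[
\langle x,y\rangle_S=\epsilon(q)\int_Sx\cup w(\eta,h)y\qquad\text{for }y\in\hH^q(S).
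\]
By (\ref{eqn:weyl}), the Lefschetz decomposition is orthogonal for this form, and the form is non-degenerate and $(-1)^q$-symmetric on $\hH^q(S)$. The next lemma is essentially \cite[Theorem 3.11]{Kl}. We check it for our normalization.

\begin{lm}\label{lm:kleiman}
Assume (D) and (I). Let $a\colon\hH^*(S)\to\hH^*(S')$ be a non-zero algebraic map, and define $a^\dagger$ by $\langle ay,y'\rangle_{S'}=\langle y,a^\dagger y'\rangle_S$. Then $\Tr(a^\dagger a)$ is a positive rational number.
\end{lm}
\begin{proof}
By Lemma~\ref{lm:lowering}, the Lefschetz components of an algebraic class are algebraic. We have $\epsilon(q+2i)=(-1)^i\epsilon(q)$ and $\epsilon(2j)=(-1)^j$. So (\ref{eqn:weyl}) and (I) give $\langle z,z\rangle>0$ for every non-zero algebraic class $z$ on any polarized variety.

Give $S\times S'$ the sum of the two ample classes. Since $\epsilon(q+q')=(-1)^{qq'}\epsilon(q)\epsilon(q')$, the form on $\hH^*(S\times S')$ is the tensor product, without signs, of the forms on the factors. The operator $w(\eta,h)$, its inverse, and the K\"unneth projectors are algebraic. Hence $a(y)=\sum_i\langle x_i,y\rangle x_i'$ for an algebraic class $z=\sum_ix_i\otimes x_i'$, where $x_i$ and $x_i'$ are homogeneous of the same parity. Then $a^\dagger(y')=\sum_i\langle y',x_i'\rangle x_i$, and
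\[
\Tr(a^\dagger a)=\sum_{i,j}\langle x_i,x_j\rangle\langle x_i',x_j'\rangle=\langle z,z\rangle>0.\qedhere
\]
\end{proof}

\section{Example}

It is tempting to cover $\cX$ by small algebraizable charts and argue with each one separately. This section shows that local descriptions of the nearby cycles do not suffice. It is not used later.

Let $X$ be a Tate curve with a strictly semistable model $\cX$ whose special fiber $Y$ consists of two lines meeting in two points. The dual graph of $Y$ is a circle. Let $\cL$ be the lisse sheaf of rank two on $Y$ that is constant on the complement of either node and has monodromy $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ around the circle. The perverse sheaf $\Psi_{\cX}\otimes\cL$, with its Galois action, is Zariski locally isomorphic to $\Psi_{\cX}^{\oplus2}$.

The middle cohomology of this sheaf is $\hH^1_{\et}(X_{\bC_p},\cL)$. Its part of weight $2$ is the first homology of the circle with coefficients in $\cL(-1)$, namely $\ker(u-1)(-1)$. Its part of weight $0$ is the first cohomology of the circle, namely $\coker(u-1)$. The operator $N$ is induced by the identity map from $1$-chains to $1$-cochains. It is therefore a multiple of the natural map $\ker(u-1)\to\coker(u-1)$, which is zero. Thus weight-monodromy fails for this sheaf. The argument below avoids the problem by using one chart that contains both nodes.

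\section{Weight spectral sequences from an affine chart}

No conjectures are assumed in this section.

\subsection{Restriction to affine space}

We fix an integer $d\geq0$ and put $\bP=\bP^n_k$. The purpose of this subsection is to define $E^\circ(\cF)$ and to show that it only depends on the restriction of $\cF$ to affine space.

Let $S$ be of finite type over $k$. A \emph{Galois sheaf} on $S$ is a mixed perverse $\bQ_\ell$-sheaf on $S_{\ok}$ with a compatible continuous action of an open subgroup of $G_K$, in the sense of \cite[\S1.1]{HZ}. Morphisms are required to be equivariant for some open subgroup. A Galois sheaf $\cF$ has a functorial weight filtration $W_\bullet$ and a functorial monodromy operator $N\colon\cF\to\cF(-1)$; see \cite[Theorems 1.1.2 and 1.1.3]{HZ}. We normalize $N$ by one fixed tame character, so that it does not change when the open subgroup shrinks. We use the decreasing indexing
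\[
W^m\cF=W_{d-m}\cF,\qquad\gr^m\cF=W^m\cF/W^{m+1}\cF.
\]
Each $\gr^m\cF$ is semisimple over $\ok$ by \cite[Th\'eor\`eme 5.3.8]{BBD}. All cohomology and $\Ext$ groups below are taken over $\ok$.

\begin{defn}
A \emph{bigraded module} is a finite-dimensional $\bQ_\ell$-vector space $E=\bigoplus E^{j,m}$ with pairwise commuting operators $L$, $N$, $\delta$ of bidegrees $(2,0)$, $(0,2)$, $(1,1)$. We do not require that $\delta^2=0$.
\end{defn}

\begin{construction}
For a Galois sheaf $\cF$ on $\bP$, put $E^{j,m}(\cF)=\hH^j(\bP,\gr^m\cF)$. Let $L$ be the cup product with the hyperplane class, and let $N$ be induced by the monodromy operator. Let $\delta$ be induced by the classes $c^m\in\Ext^1(\gr^m\cF,\gr^{m+1}\cF)$ of the extensions $W^m\cF/W^{m+2}\cF$. This defines a bigraded module $E(\cF)$ with $\delta^2=0$.

Now let $\iota\colon\bA\to\bP$ be the complement of a hyperplane. By semisimplicity, there is a unique decomposition
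\[
\gr^m\cF=(\gr^m\cF)^\circ\oplus(\gr^m\cF)^\infty
\]
in which the first summand is $\iota_{!*}\iota^*\gr^m\cF$ and the second is supported in the hyperplane. It gives a decomposition $E(\cF)=E^\circ(\cF)\oplus E^\infty(\cF)$ that is preserved by $L$ and $N$. We make $E^\circ(\cF)$ a bigraded module by composing $\delta$ with the projection onto $E^\circ(\cF)$.
\end{construction}

The complex $E(\cF)$ is the first page of a spectral sequence converging to $\hH^*(\bP,\cF)$. The space $E^{j,m}(\cF)$ is pure of weight $d+j-m$ by \cite{De}. Hence the higher differentials vanish, and
\begin{equation}\label{eqn:E2}
\hH\bigl(E(\cF),\delta\bigr)^{j,m}=\gr^W_{d+j-m}\hH^j(\bP,\cF).
\end{equation}

\begin{lm}\label{lm:local}
Let $\cF_1$ and $\cF_2$ be Galois sheaves on $\bP$. If $\iota^*\cF_1$ is a direct summand of $\iota^*\cF_2$, then the bigraded module $E^\circ(\cF_1)$ is a direct summand of $E^\circ(\cF_2)$.
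\end{lm}
\begin{proof}
We first show that for perverse sheaves $P$ and $Q$ on $\bA$, the restriction map
\begin{equation}\label{eqn:ext}
\Ext^1(\iota_{!*}P,\iota_{!*}Q)\to\Ext^1(P,Q)
\end{equation}
is injective. Let $M$ be an extension of $\iota_{!*}P$ by $\iota_{!*}Q$. Neither of these two sheaves has a non-zero subobject or quotient supported in the hyperplane, so the same holds for $M$. Thus $M=\iota_{!*}\iota^*M$. Applying $\iota_{!*}$ to a splitting of $\iota^*M$ gives a splitting of $M$.

Now let $\phi\colon\iota^*\cF_1\to\iota^*\cF_2$ be any morphism of Galois sheaves. It respects $W$ and $N$. So it induces maps $\phi^m=\iota_{!*}\gr^m\phi\colon(\gr^m\cF_1)^\circ\to(\gr^m\cF_2)^\circ$ that commute with $N$. Let $c_i^m\in\Ext^1((\gr^m\cF_i)^\circ,(\gr^{m+1}\cF_i)^\circ)$ be the component of the extension class of $\cF_i$. The classes $\phi^{m+1}c_1^m$ and $c_2^m\phi^m$ agree on $\bA$, so they are equal by the injectivity of (\ref{eqn:ext}). Therefore $\phi$ induces a morphism of bigraded modules $E^\circ(\cF_1)\to E^\circ(\cF_2)$. This construction respects composition and identities, which proves the lemma.
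\end{proof}

\subsection{Algebraization}

We now prove Theorem~\ref{thm:intro-alg}. Let $\cX$ be either an admissible formal $\cO_K$-scheme or a flat $\cO_K$-scheme of finite type, and suppose that its generic fiber $X$ is smooth of pure dimension $d$. Then $\Psi_{\cX}=\rR\Psi\bQ_\ell[d]$ is a Galois sheaf on the special fiber $Y$ by \cite[Theorem 1.2.1]{HZ}. Its formation is local on $\cX$. A scheme and its $p$-adic completion have the same nearby cycles \cite[Theorem 3.5.13]{Hu}. For a formal scheme we have
\begin{equation}\label{eqn:nearby}
\hH^j(Y,\Psi_{\cX})=\hH^{d+j}_{\et}(X_{\bC_p},\bQ_\ell).
\end{equation}

\begin{thm}\label{thm:algebraization}
Let $\cX$ be an admissible formal $\cO_K$-scheme whose generic fiber is smooth of pure dimension $d$ and whose special fiber $Y$ is a closed subscheme of $\bP$. After a finite extension of $K$, there exist
\begin{itemize}
\item a hyperplane in $\bP$,
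\item finitely many projective strictly semistable schemes $\cZ_\alpha$ of relative dimension $d$ over the rings of integers of finite extensions of $K$, and
\item morphisms $f_\alpha$ from the special fibers of the $\cZ_\alpha$ to $\bP$,
\end{itemize}
such that the bigraded module $E(\Psi_{\cX})$ is a direct summand of $\bigoplus_\alpha E^\circ\bigl(\pH^0(\rR f_{\alpha*}\Psi_{\cZ_\alpha})\bigr)$.
\end{thm}
Here the direct images are formed on geometric special fibers.
\begin{proof}
After enlarging $K$, choose a hyperplane that contains the support of no simple constituent of $\Psi_{\cX}$. Then $E(\Psi_{\cX})=E^\circ(\Psi_{\cX})$.

The open subscheme $U=Y\cap\bA$ is affine, so it underlies an affine open formal subscheme of $\cX$ with smooth generic fiber. By Elkik's theorem (\cite[Th\'eor\`eme 7]{El}; see also \cite[Proposition 3.3.1]{Te}), this formal scheme is the completion of a flat affine $\cO_K$-scheme $\cU=\Spec B$ of finite type with smooth generic fiber. We discard the components of $\cU$ that miss the special fiber, so that $\cU_K$ has pure dimension $d$. Enlarging $K$ again, we may assume that the components of $\cU_K$ are geometrically irreducible.

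Lift the coordinate functions of $U\subset\bA$ to $B$. This gives a morphism $\cU\to\bP^n_{\cO_K}$. By closing up its graph in the product of $\bP^n_{\cO_K}$ with a projective compactification of $\cU$, we obtain a flat projective $\cO_K$-scheme $\overline{\cU}$ that contains $\cU$ as a dense open subscheme. It carries an extension $g\colon\overline{\cU}\to\bP^n_{\cO_K}$ of this morphism.

Apply \cite[Theorem 6.5]{dJ} to each irreducible component of $\overline{\cU}$. We get alterations $\rho_\alpha\colon\cZ_\alpha\to\overline{\cU}$ of the components, where each $\cZ_\alpha$ is projective and strictly semistable over the ring of integers of a finite extension of $K$. Let $f_\alpha$ be the special fiber of $g\rho_\alpha$.

Over the smooth variety $\cU_{\overline K}$, consider the pullback and trace maps
\[
\bQ_\ell\to\bigoplus_\alpha\rR\rho_{\alpha*}\bQ_\ell\to\bQ_\ell.
\]
On each connected component, their composite is multiplication by a positive integer. Both maps are equivariant for an open subgroup of $G_K$. Nearby cycles commute with proper direct image, so $\Psi_{\cX}|_U=\Psi_{\cU}$ is an equivariant direct summand of $\cK|_U$, where $\cK=\bigoplus_\alpha\rR\rho_{\alpha*}\Psi_{\cZ_\alpha}$.

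The subscheme $U$ is open in $g^{-1}(\bA)$. It is also closed there, because $U\to\bA$ is a closed immersion and $g$ is separated. Hence the direct image of $\cK|_U$ to $\bA$ is a direct summand of $\iota^*\rR g_*\cK$. Taking $\pH^0$, we see that $\iota^*\Psi_{\cX}$ is a direct summand of $\bigoplus_\alpha\iota^*\,\pH^0(\rR f_{\alpha*}\Psi_{\cZ_\alpha})$. The theorem now follows from Lemma~\ref{lm:local}.
\end{proof}

\subsection{Direct images of semistable nearby cycles}\label{subsection:semistable}

In this subsection, $\cZ$ is a projective strictly semistable scheme of relative dimension $d$ with geometric special fiber $Z$, and $f\colon Z\to\bP$ is a morphism. We describe $E(\cF)$ for $\cF=\pH^0(\rR f_*\Psi_{\cZ})$ in terms of the strata of $Z$.

Let $Z^{(r)}$ be the disjoint union of the $(r+1)$-fold intersections of components of $Z$. It is smooth and projective of dimension $d-r$. We recall the computation of Rapoport and Zink \cite{RZ}, with the signs of \cite[Corollary 2.8 and Proposition 2.10]{TS}. The sheaf $\gr^m\Psi_{\cZ}$ is the sum of the direct images of $\bQ_{\ell,Z^{(a+b)}}(-a)[d-a-b]$ over all $a,b\geq0$ with $b-a=m$. Thus
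\begin{equation}\label{eqn:V}
V:=\bigoplus_m\hH^*(Z,\gr^m\Psi_{\cZ})=\bigoplus_{a,b\geq0}\hH^*(Z^{(a+b)})\,u_{a,b},
\end{equation}
where the symbols $u_{a,b}$ label the summands and $u_{-1,b}=0$. The differential $D$ and the monodromy operator are given, each up to a non-zero constant that we ignore, by
\begin{equation}\label{eqn:DN}
D(xu_{a,b})=(\partial^*x)u_{a,b+1}+(\partial_*x)u_{a-1,b},\qquad N(xu_{a,b})=xu_{a-1,b+1}.
\end{equation}
Here $\partial^*$ is the alternating sum of the restriction maps, and $\partial_*$ is its Poincar\'e dual, the alternating sum of the Gysin maps.

Call a complex $\cK$ on $\bP_{\ok}$ \emph{split} if it is a finite direct sum of shifts of simple perverse sheaves. For such a complex, let $F^j\hH^q(\bP,\cK)$ be the image of $\hH^q(\bP,\ptau_{\leq q-j}\cK)$. Then
\[
\gr_F^j\hH^*(\bP,\cK)=\bigoplus_i\hH^j(\bP,\pH^i\cK).
\]
Every morphism $\cK\to\cK'[r]$ of split complexes respects $F$, and $L$ maps $F^j$ to $F^{j+2}$.

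Let $\cG^\bullet$ be a finitely filtered object of the derived $\infty$-category of $\bP_{\ok}$ whose graded pieces are split. The boundary maps $\gr^m\cG\to\gr^{m+1}\cG[1]$ make $V(\cG)=\bigoplus_m\hH^*(\bP,\gr^m\cG)$ into a complex filtered by $F$. They also make the perverse sheaves $\cE_1^{i,m}(\cG)=\pH^i(\gr^m\cG)$ into a complex, whose cohomology we denote by $\cE_2^{i,m}(\cG)$. The terms of this complex are semisimple, so
\[
\hH\bigl(\gr_FV(\cG)\bigr)=\bigoplus_{i,j,m}\hH^j\bigl(\bP,\cE_2^{i,m}(\cG)\bigr).
\]
The next differential in the spectral sequence of the filtered complex $V(\cG)$ consists of maps
\begin{equation}\label{eqn:next}
\hH^j\bigl(\bP,\cE_2^{i,m}(\cG)\bigr)\to\hH^{j+1}\bigl(\bP,\cE_2^{i,m+1}(\cG)\bigr),
\end{equation}
which are functorial in $\cG$.

We apply this to $\cG^m=\rR f_*W^m\Psi_{\cZ}$. Its graded pieces are split by the decomposition theorem \cite[5.3.8 and 5.4.5]{BBD}, and $V(\cG)$ is the complex $(V,D)$.

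\begin{lm}\label{lm:differential}
We have $\cE_2^{0,m}(\cG)=\gr^m\cF$, compatibly with $N$. For $i=0$, the map (\ref{eqn:next}) is the operator $\delta$ of $E(\cF)$.
\end{lm}
\begin{proof}
The sheaves $\cE_1(\cG)$ and $\cE_2(\cG)$ are the first two pages of a spectral sequence converging to the perverse cohomology of $\rR f_*\Psi_{\cZ}$. The sheaf $\cE_1^{i,m}(\cG)$ is pure of weight $d-m+i$, and the $r$-th differential sends $(i,m)$ to $(i+1,m+r)$. Hence the spectral sequence degenerates at the second page, and the image of $\pH^0\cG^m$ in $\cF$ is $W^m\cF$. This proves the first claim.

Put $\cT^m=\ptau_{\leq0}\cG^m$. There are natural maps of filtered objects
\begin{equation}\label{eqn:zigzag}
\cG^\bullet\longleftarrow\cT^\bullet\longrightarrow W^\bullet\cF.
\end{equation}
The long exact sequences of perverse cohomology show that $\cE_1^{i,m}(\cT)\to\cE_1^{i,m}(\cG)$ is an isomorphism for $i<0$, and that its source vanishes for $i>0$. For $i=0$, they identify the source with the image of $\pH^0\cG^m\to\cE_1^{0,m}(\cG)$. By degeneration, this image is the kernel of the first differential.

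In particular, $\gr^m\cT\to\gr^m\cG$ is injective on all perverse cohomology sheaves. Since $\gr^m\cG$ is split, composing with a projection onto a suitable direct summand gives an isomorphism. So $\gr^m\cT$ is split, and (\ref{eqn:next}) is defined for all three objects in (\ref{eqn:zigzag}). By the previous paragraph, both arrows in (\ref{eqn:zigzag}) induce isomorphisms on $\cE_2^{0,m}$. For $W^\bullet\cF$, the map (\ref{eqn:next}) is $\delta$ by definition. The second claim follows by functoriality.
\end{proof}

\section{Formality from the standard conjectures}

\subsection{Statement of the main theorem}

The following theorem is proved in Subsection~\ref{subsection:consequences}, where we also deduce the rest of Theorem~\ref{thm:intro}.

\begin{thm}\label{thm:main}
Assume the standard conjectures. Let $\cX$ be an admissible formal $\cO_K$-scheme with projective special fiber $Y$ and smooth generic fiber $X$ of pure dimension $d$. Let $L$ be the class of an ample line bundle on $Y$, and write $\hH^i=\hH^i_{\et}(X_{\bC_p},\bQ_\ell)$. Then, for all $i,j,m\geq0$, the maps
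\[
N^m\colon\gr^W_{i+m}\hH^i\to\gr^W_{i-m}\hH^i\qquad\text{and}\qquad L^j\colon\hH^{d-j}\to\hH^{d+j}
\]
are isomorphisms.
\end{thm}

\subsection{Semisimple Lefschetz modules}

This subsection isolates the linear algebra used in the proof.

\begin{defn}
A bigraded module $E$ is a \emph{Lefschetz module} if $L$ forms a Lefschetz pair with the first grading and $N$ forms a Lefschetz pair with the second. Then $\fsl\times\fsl$ acts on $E$. We call $E$ \emph{semisimple} if it is a semisimple module over the associative algebra generated by $\fsl\times\fsl$ and $\delta$.
\end{defn}

Finite direct sums of semisimple Lefschetz modules are semisimple Lefschetz modules. The same holds for direct summands in the category of bigraded modules, since an idempotent that commutes with a Lefschetz pair commutes with the associated $\fsl$. Multiplying $N$ or $\delta$ by a non-zero constant does not affect these notions.

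\begin{lm}\label{lm:hodge}
Let $E$ be a semisimple Lefschetz module with $\delta^2=0$. Then each simple submodule of $E$ is either killed by $\delta$ or acyclic for $\delta$. In particular, $\hH(E,\delta)$ is a Lefschetz module.
\end{lm}
\begin{proof}
We may assume that $E$ is simple and that $\delta\neq0$. For the adjoint action of $\fsl\times\fsl$ on $\End(E)$, the operator $\delta$ is a highest weight vector of weight $(1,1)$. So it generates a representation $Q\subset\End(E)$ isomorphic to the tensor product of the two standard representations. This representation has a non-degenerate invariant symmetric form $(\ ,\ )$.

The representation $\Sym^2Q$ is the sum of a trivial representation and the irreducible representation generated by $\delta\cdot\delta$. Since $\delta^2=0$, the anticommutator $\Sym^2Q\to\End(E)$ kills the second summand. Thus there is an operator $\Delta$, commuting with $\fsl\times\fsl$, such that
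\[
qq'+q'q=(q,q')\Delta\qquad\text{for all }q,q'\in Q.
\]
If $q$ is not isotropic, then $\Delta$ is a multiple of $q^2$ and so commutes with $q$. Such elements span $Q$. Hence $\Delta$ is an endomorphism of the simple module $E$, and it is either zero or invertible.

Suppose that $\Delta=0$. Then the elements of $Q$ anticommute, so $Q^5E=0$. The subspace $QE$ is therefore a proper submodule, hence zero, and this contradicts $\delta\neq0$. So $\Delta$ is invertible. Choose $q$ with $(\delta,q)=1$. Then $q\Delta^{-1}$ is a contracting homotopy for $\delta$.
\end{proof}

\subsection{Semisimplicity of the affine part}

We return to the notation $\cZ$, $f$, $\cF$, $V$ of Subsection~\ref{subsection:semistable}. We fix an arbitrary hyperplane in $\bP$ and assume the standard conjectures. Our goal is the following.

\begin{pr}\label{pr:semisimple}
The bigraded module $E^\circ(\cF)$ is a semisimple Lefschetz module.
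\end{pr}

Put $R=R(V)$. We write $L$ for the pullback of the hyperplane class to $Z$, and we choose an ample class $\eta$ on $Z$. By (\ref{eqn:DN}), the operators $L$, $\eta$, $N$, $D$ lie in $R$ and commute pairwise. Let $h$ and $h_N$ act on $\hH^q(Z^{(a+b)})u_{a,b}$ by $q-(d-a-b)$ and $b-a$, respectively. They lie in $R$, and $(N,h_N)$ is a Lefschetz pair.

Define a perfect pairing on $V$ by
\[
\psi(xu_{a,b},\,yu_{b,a})=\int_{Z^{(a+b)}}x\cup y,
\]
with all other pairs of summands orthogonal. For $c\in R$, define the transpose $c^t\in R$ by $\psi(cx,y)=\psi(x,c^ty)$. Elements of $R$ preserve the parity of $q$, so transposition is an anti-involution of $R$. It fixes $L$, $\eta$, $N$ and $D$, and it changes the signs of $h$ and $h_N$.

We first split the filtration $F$ by an algebraic operator.

\begin{lm}\label{lm:splitting}
There is an element $h_L\in R$ that commutes with $h$, $h_N$ and $N$, satisfies $[h_L,L]=2L$ and $h_L^t=-h_L$, preserves $F$, and acts on $\gr^j_FV$ by $j$. It can be chosen to preserve the cohomology of each connected component of each stratum in (\ref{eqn:V}).
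\end{lm}
\begin{proof}
Let $S$ be a connected component of some $Z^{(r)}$. The hard Lefschetz theorem for pure perverse sheaves \cite[Th\'eor\`eme 5.4.10]{BBD} shows that $L^j\colon\gr_F^{-j}\hH^*(S)\to\gr_F^j\hH^*(S)$ is bijective for $j\geq0$. So $F$ is the monodromy filtration of the nilpotent operator $L$, indexed decreasingly \cite[Proposition 1.6.1]{De}. Since $L$ is self-adjoint for Poincar\'e duality, uniqueness of this filtration gives $(F^j)^\perp=F^{1-j}$.

By the Jacobson--Morozov theorem, $L$ extends to an $\fsl$-triple in the semisimple algebra $R(\hH^*(S))$; if $L=0$, we take the zero triple. The neutral element $h'$ of the triple satisfies $[h',L]=2L$, preserves $F$, and acts on $\gr_F^j$ by $j$. These three properties persist if we replace $h'$ by its component of cohomological degree zero. They also hold for $-h'^{\,t}$, and hence for $(h'-h'^{\,t})/2$. We let $h_L$ act by this last operator on every copy of $\hH^*(S)$ in $V$.
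\end{proof}

The eigenspaces of $h_L$ split $F$, and we use them to identify $V$ with $\gr_FV$. Since $\eta$ and $D$ preserve $F$, we can write
\[
\eta=\eta_0+\eta_1+\cdots,\qquad D=D_0+D_1+\cdots,
\]
where the subscript is the eigenvalue of $\ad h_L$. All these components lie in $R$, are fixed by transposition, and commute with $L$ and $N$.

The operator $h-h_L$ acts by $i$ on $\hH^j(\bP,\cE_1^{i,m}(\cG))$. The relative hard Lefschetz theorem \cite[Th\'eor\`eme 5.4.10]{BBD} therefore says that $(\eta_0,h-h_L)$ is a Lefschetz pair. So we have three pairwise commuting Lefschetz pairs
\begin{equation}\label{eqn:pairs}
(L,h_L),\qquad(\eta_0,h-h_L),\qquad(N,h_N).
\end{equation}
By Lemma~\ref{lm:lowering}, they generate three commuting copies of $\fsl$ in $R$. Each copy is stable under transposition, by uniqueness of the lowering operator.

\begin{lm}\label{lm:positivity}
Let $A\subset R$ be a subalgebra that is stable under transposition, contains two of these copies of $\fsl$, and commutes with the third. Then $A$ is semisimple.
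\end{lm}
\begin{proof}
Put $\tilde h=h+h_N$, and let $C\in R$ act on the $r$-eigenspace of $\tilde h$ by $\epsilon(d+r)$. On $\hH^q(Z^{(a+b)})u_{a,b}$ it acts by $\epsilon(q+2b)=(-1)^b\epsilon(q)$. For a Lefschetz pair $(e,\tilde h)$ in $R$, write $w_e=w(e,\tilde h)$ and define
\[
c^{\dagger_e}=(w_eC)^{-1}c^t(w_eC),\qquad B_e(c,c')=\Tr(c^{\dagger_e}c')\qquad(c,c'\in R).
\]
The form $B_e$ is $\bQ$-valued and non-degenerate. By Lemma~\ref{lm:lowering}, it depends continuously on $e$.

\emph{Step 1. If $\xi$ is a rational ample class on $Z$, then $B_{\xi+N}$ is symmetric and positive definite.} For $e=\xi+N$ we have $w_e=w(\xi,h)w(N,h_N)$. By (\ref{eqn:weyl}), the operator $w(N,h_N)$ sends $xu_{a,b}$ to $(-1)^b\frac{b!}{a!}xu_{b,a}$. Hence the summands in (\ref{eqn:V}) are orthogonal for the form $\psi(x,w_eCy)$. On the summand with label $u_{a,b}$, this form is $\frac{b!}{a!}$ times the sum of the forms $\langle\ ,\ \rangle_S$ defined by $\xi$ on the components $S$ of $Z^{(a+b)}$. The operator $c^{\dagger_e}$ is the adjoint of $c$ for this form. The form is $(-1)^q$-symmetric and $c$ preserves the parity of $q$, so $B_e$ is symmetric. Positivity follows by applying Lemma~\ref{lm:kleiman} to the matrix entries of $c$.

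\emph{Step 2. For $e_0=L+\eta_0+N$, the form $B_{e_0}$ is positive definite.} The pair $(e_0,\tilde h)$ is a Lefschetz pair, being the sum of the pairs (\ref{eqn:pairs}). Let $s>0$ be rational, and put $g_s=s^{h_L}\in R$. We have $g_s^t=g_s^{-1}$, and $g_s$ commutes with $\tilde h$ and $C$. So conjugation by $g_s$ is an isometry from $B_e$ to $B_{g_seg_s^{-1}}$. The class $s^{-2}L+\eta$ is ample, and
\[
e_s:=g_s\bigl(s^{-2}L+\eta+N\bigr)g_s^{-1}=e_0+s\eta_1+s^2\eta_2+\cdots.
\]
By Step 1, the form $B_{e_s}$ is symmetric and positive definite. Letting $s$ tend to $0$, we find that $B_{e_0}$ is symmetric and positive semidefinite. It is non-degenerate, so it is positive definite.

\emph{Step 3. We conclude.} Let $A'$ be the algebra generated by $A$ and the third copy of $\fsl$. It is stable under transposition and contains $w_{e_0}^{\pm1}$ and $C$. So it is stable under $\dagger_{e_0}$. If $c$ lies in a nilpotent ideal of $A'$, then $c^{\dagger_{e_0}}c$ is nilpotent. Hence $B_{e_0}(c,c)=0$, and $c=0$. Finally, the radical of $A$ generates a nilpotent ideal of $A'$, because the third copy of $\fsl$ commutes with $A$. So the radical of $A$ is zero.
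\end{proof}

Decomposing the semisimple sheaves $\cE_1^{i,m}(\cG)$ by supports gives $V=\gr_FV=V^\circ\oplus V^\infty$, where $V^\infty$ comes from the constituents supported in the hyperplane. Let $\pi^\circ$ be the projector onto $V^\circ$.

\begin{lm}\label{lm:support}
The projector $\pi^\circ$ lies in $R$ and is fixed by transposition.
\end{lm}
\begin{proof}
It is enough to treat one connected component $S$ of a stratum. Put $r=\dim S$ and $\cK=\rR f_*\bQ_{\ell,S}[r]$. Let $J\subset\End(\hH^*(S))$ be the space of operators induced by those endomorphisms of $\cK$ that restrict to zero on $\bA$. Elements of $J$ preserve $F$. On the associated graded space, they kill $\hH^*(S)^\circ$ and have image in $\hH^*(S)^\infty$. Since $\cK$ is split, some element of $J$ induces the projector onto $\hH^*(S)^\infty$. Therefore
\begin{equation}\label{eqn:supports}
\hH^*(S)^\infty=\sum_{c\in J}\operatorname{im}(\gr_Fc),\qquad\hH^*(S)^\circ=\bigcap_{c\in J}\ker(\gr_Fc).
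\end{equation}

By \cite[\S2]{CH}, the space $\End(\cK)$ is the Borel--Moore homology group $\hH_{2r}(S\times_{\bP}S)$. This identification commutes with restriction to open subsets of $\bP$, and the action on $\hH^*(S)$ is obtained by pushing forward to $S\times S$. Let $T\subset S\times_{\bP}S$ be the preimage of the hyperplane. The localization sequence shows that $J$ is the image of $\hH_{2r}(T)\to\hH^{2r}(S\times S)$. Since $T$ is stable under exchanging the two factors, we have $J^t=J$. Together with (\ref{eqn:supports}) and $h_L^t=-h_L$, this shows that $\hH^*(S)^\circ$ is the orthogonal of $\hH^*(S)^\infty$ under Poincar\'e duality. So $\pi^\circ$ is fixed by transposition, and it remains to show that the subspace $\hH^*(S)^\infty$ is algebraic.

By \cite{dJ}, there is a surjection $T'\to T$ with $T'$ smooth and projective, and it extends to a proper hypercover of $T$ by smooth projective varieties. Hence the kernel of $\hH^q(T)\to\hH^q(T')$ has weights less than $q$. Since $\hH^q(S\times S)$ is pure of weight $q$, its pullback maps to $T$ and to $T'$ have the same kernel. Dually, $J$ is the image of $\hH_{2r}(T')$.

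Let $p_1,p_2\colon T'\to S$ be the projections. The span $JF^j$ of the subspaces $c(F^j)$, for $c\in J$, is the image of the algebraic subspace $\hH_{2r}(T')\otimes F^j\subset\hH^*(T'\times S)$ under the algebraic map $\gamma\otimes x\mapsto p_{2*}(\gamma\cup p_1^*x)$. So $JF^j$ is algebraic. By (\ref{eqn:supports}), the space $\hH^*(S)^\infty$ is the sum over $j$ of the projections of $JF^j$ to the $j$-eigenspace of $h_L$. It is therefore algebraic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:semisimple}]
We apply Lemma~\ref{lm:positivity} twice.

\emph{Step 1. We cut out the cohomology of $D_0$ by a projector.} We have $D_0^2=0$, and $D_0$ commutes with $\eta_0$, $N$, $L$ and $h_L$. It has weight $1$ for both $h-h_L$ and $h_N$. Let $A_0\subset R$ be the algebra generated by $D_0$ and the copies of $\fsl$ attached to $\eta_0$ and $N$. It is semisimple by Lemma~\ref{lm:positivity}, and so is $A_0\otimes\bQ_\ell$. Thus $V$ is a semisimple Lefschetz module for the operators $(\eta_0,N,D_0)$.

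Let $\pi_0\in A_0$ be the central idempotent such that $1-\pi_0$ generates the two-sided ideal $A_0D_0A_0$. This ideal is stable under transposition, so $\pi_0^t=\pi_0$. The operator $D_0$ vanishes on $\pi_0V$, and it is non-zero on every simple submodule of $(1-\pi_0)V$. By Lemma~\ref{lm:hodge}, the complex $(1-\pi_0)V$ is acyclic. Hence $\hH(\gr_FV)=\pi_0V$. Under this identification, the differential (\ref{eqn:next}) is $\pi_0D_1\pi_0$.

\emph{Step 2. We pass to the affine part.} The projector $\pi^\circ$ commutes with $L$ and with the gradings. It also commutes with $\eta_0$, $N$ and $D_0$, since these are induced by morphisms of semisimple perverse sheaves. So it commutes with $\pi_0$ and with all three copies of $\fsl$. Put
\[
\pi=\pi^\circ\pi_0,\qquad\delta^\circ=\pi D_1\pi.
\]
By Lemma~\ref{lm:support}, both operators lie in $R$ and are fixed by transposition. By Lemma~\ref{lm:differential} and Step 1, the bigraded module $E^\circ(\cF)$ is the kernel of $h-h_L$ on $\pi V$, with gradings $h_L$, $h_N$ and operators $L$, $N$, $\delta^\circ$.

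The operator $\delta^\circ$ commutes with $h-h_L$, because $D_1$ has weight $1$ for both $h$ and $h_L$. The component of weight $1$ of the identity $[\eta,D]=0$ reads
\[
[\eta_0,D_1]+[\eta_1,D_0]=0.
\]
Since $\pi D_0=D_0\pi=0$, multiplying by $\pi$ on both sides gives $[\eta_0,\delta^\circ]=0$. Thus $\delta^\circ$ commutes with the copy of $\fsl$ attached to $\eta_0$.

Let $A\subset R$ be the algebra generated by $\pi$, $\delta^\circ$, and the copies of $\fsl$ attached to $L$ and $N$. It is semisimple by Lemma~\ref{lm:positivity}. The space $E^\circ(\cF)$ is a module over $A\otimes\bQ_\ell$ on which $\pi$ acts as the identity. It is therefore a semisimple Lefschetz module.
\end{proof}

\subsection{Weight-monodromy and formality}\label{subsection:consequences}

We now combine Theorem~\ref{thm:algebraization} with Proposition~\ref{pr:semisimple}, and then pass to $p$-adic coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
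The assertions do not change if we enlarge $K$ or replace $L$ by a positive multiple. So we may assume that $L$ is the hyperplane class of an embedding $Y\subset\bP$ to which Theorem~\ref{thm:algebraization} applies. By that theorem and Proposition~\ref{pr:semisimple}, the bigraded module $E(\Psi_{\cX})$ is a direct summand of a semisimple Lefschetz module. Hence it is itself a semisimple Lefschetz module.

On $E(\Psi_{\cX})$ we have $\delta^2=0$, so its cohomology is a Lefschetz module by Lemma~\ref{lm:hodge}. By (\ref{eqn:E2}) and (\ref{eqn:nearby}), this cohomology is $\gr^W_{d+j-m}\hH^{d+j}$ in bidegree $(j,m)$. The Lefschetz property of $N$ is the first assertion. The Lefschetz property of $L$ says that $L^j\colon\hH^{d-j}\to\hH^{d+j}$ is bijective on the graded pieces of the weight filtration, which gives the second.
\end{proof}

\begin{lm}\label{lm:padic}
Assume (D), together with its analog for rational crystalline cohomology. Let $X$ be a smooth proper rigid-analytic space over $K$. Then $\hH^i_{\et}(X_{\bC_p},\bQ_p)$ satisfies the weight-monodromy conjecture if and only if $\hH^i_{\et}(X_{\bC_p},\bQ_\ell)$ does.
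\end{lm}
\begin{proof}
We use the following results of Binda, Gallauer and Vezzani \cite[Theorems 1.3 and 1.7, Remark 1.9, and \S4]{BGV}. After a finite extension of $K$, the rigid motive of $X$ is given by a compact Voevodsky motive $M$ over $k$, with rational coefficients, together with a morphism $N\colon M\to M(-1)$. The $\ell$-adic realization of $(M,N)$ is the $\ell$-adic cohomology of $X$ with its Frobenius and monodromy operators. The rigid realization of $(M,N)$ is the Hyodo--Kato cohomology of $X$ with its operators $\varphi$ and $N$. By the comparison theorem of \cite{CN}, Hyodo--Kato cohomology computes $D_{\mathrm{pst}}$ of the $p$-adic \'etale cohomology of $X$.

The weight complex of $M$ is a bounded complex of Chow motives over $k$, and $N$ induces a chain map from it to its Tate twist \cite{Bo}. For either realization, the first page of the weight spectral sequence is obtained by applying $\ell$-adic or crystalline cohomology to this complex. By purity \cite{De,KM}, the second page is the associated graded space for the Frobenius weights.

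Under our assumptions, both cohomology theories are exact faithful functors on the abelian category of numerical motives over $\ok$. They have the same K\"unneth projectors by \cite{KM}. So the maps $N^m\colon\gr^W_{i+m}\hH^i\to\gr^W_{i-m}\hH^i$ in the two theories are realizations of one morphism of numerical motives. Each of them is bijective exactly when that morphism is an isomorphism.
\end{proof}

\begin{cor}\label{cor:formality}
Assume the standard conjectures, and let $X$ be a smooth rigid-analytic space over $K$ with projective reduction. Then $\RGamma_{\et}(X_{\bC_p},\bQ_\ell)$ is formal. If the crystalline analog of (D) also holds, then the groups $\hH^i_{\et}(X_{\bC_p},\bQ_p)$ satisfy the weight-monodromy conjecture, and the $E_\infty$-algebras $\RGamma_{\et}(X_{\bC_p},\bQ_p)$ and $\RGamma_{\mathrm{dR}}(X/K)$ are formal.
\end{cor}
\begin{proof}
Choose a formal model with projective special fiber. The closure in it of a connected component of $X$ again has projective special fiber, so we may assume that $X$ has pure dimension. Theorem~\ref{thm:main} gives weight-monodromy with $\bQ_\ell$-coefficients. Under the additional hypothesis, Lemma~\ref{lm:padic} gives it with $\bQ_p$-coefficients. In both cases, formality follows from Theorem~\ref{thm:PZ}.
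\end{proof}

\begin{thebibliography}{DGMS75}

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BGV23]{BGV} F.~Binda, M.~Gallauer, and A.~Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem[Bon11]{Bo} M.~Bondarko, \emph{$\mathbf{Z}[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011), 1434--1446.

\bibitem[CH00]{CH} A.~Corti and M.~Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math. J. 103 (2000), 459--522.

\bibitem[CN21]{CN} P.~Colmez and W.~Nizio{\l}, \emph{On the cohomology of $p$-adic analytic spaces, II: the $C_{\mathrm{st}}$-conjecture}, arXiv:2108.12785.

\bibitem[dCM05]{dCM} M.~de Cataldo and L.~Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 693--750.

\bibitem[dCM15]{dCM2} M.~de Cataldo and L.~Migliorini, \emph{The projectors of the decomposition theorem are motivated}, Math. Res. Lett. 22 (2015), 1061--1088.

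\bibitem[Del80]{De} P.~Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[DGMS75]{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan, and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975), 245--274.

\bibitem[dJ96]{dJ} A.~J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem[Elk73]{El} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

\bibitem[GNA90]{GNA} F.~Guill\'en and V.~Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990), 133--155.

\bibitem[Hub96]{Hu} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem[HZ23]{HZ} D.~Hansen and B.~Zavyalov, \emph{Arithmetic properties of $\ell$-adic \'etale cohomology and nearby cycles of rigid analytic spaces}, arXiv:2301.01800v2.

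\bibitem[Jan92]{Ja} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992), 447--452.

\bibitem[Kle68]{Kl} S.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

\bibitem[KM74]{KM} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974), 73--77.

\bibitem[PZ26]{PZ} A.~Petrov and B.~Zavyalov, \emph{Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.

\bibitem[RZ82]{RZ} M.~Rapoport and Th.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982), 21--101.

\bibitem[SaM00]{MS} M.~Saito, \emph{Monodromy filtration and positivity}, arXiv:math/0006162.

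\bibitem[SaT03]{TS} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003), 583--634.

\bibitem[Tem08]{Te} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008), 488--522.

\end{thebibliography}

\end{document}
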